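# A short proof of the honeycomb theorem on the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hales proved, with computer assistance, that the dodecahedral partition is the unique least-perimeter partition of the sphere into twelve equal areas. We give a short proof by hand. Its main tool is the triangle inequality for an asymmetric distance on the 3-sphere. The same argument removes the convexity hypothesis from Fejes Tóth's bound for any number $N\ge4$ of equal areas. In particular, the cubical partition is optimal for $N=6$.

## 1. Introduction

The *length* of a partition of the unit sphere $S^2$ into measurable regions $R_1,\dots,R_N$ is
$$L=\tfrac12\sum_i\operatorname{Per}(R_i)\in[0,\infty].$$
When finite, this is the $\mathcal H^1$-measure of the union of the reduced (current) boundaries. The regions need not be connected. Put
$$\ell_N=2\arccos\Big(\frac2{\sqrt3}\cos\frac{\pi N}{6(N-2)}\Big).$$
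For $N=4,6,12$, the radial projection of the regular tetrahedron, cube or dodecahedron has $3N-6$ edges of length $\ell_N$, meeting at $120^\circ$.

**Theorem.** *Let $N\ge4$. Every partition of $S^2$ into $N$ measurable sets of equal area has length*
$$L\ge(3N-6)\,\ell_N .$$
*Equality holds if and only if $N\in\{4,6,12\}$ and the partition is, up to null sets, the regular tetrahedral, cubical or dodecahedral one.*

For $N=12$, the bound $30\ell_{12}$ is six times the perimeter of the regular pentagon of area $\pi/3$. This case is the main theorem of Hales [5], including uniqueness.

### Previous results

Fejes Tóth [3] proved the bound for convex regions. Hales [5] removed convexity for $N=12$ by adapting his proof of the planar honeycomb theorem [4]. His is the only earlier proof of this case that I know. It merges small components and then applies a pentagonal isoperimetric inequality involving truncated signed areas. That inequality is proved in eleven cases, with many subcases and with interval arithmetic on a computer.

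Engelstein [2] settled $N=4$ and recorded $N=6$ as a conjecture. The recent multi-bubble theorem [6] covers at most four regions on $S^2$.

### What is new

We replace the pentagonal inequality by an estimate for a single edge, proved by one differentiation. There is no case analysis on the shapes of cells, no truncation, no merging, no polygonal isoperimetric inequality and no computer calculation. For $N=12$ there is a single numerical check, which takes two lines. As far as I know, the theorem itself is new for $N\ne4,12$, including the sharp case $N=6$.

The plan of summing an inequality over the faces, so that the effects of bending on the two sides of an edge cancel, comes from Hales [4, 5]. Encoding area as holonomy is a standard idea [8, 10]. The distance in Section 4 is Zermelo's navigation time for a wind along the Hopf fibres; see [1].

## 2. Standard facts about minimizers

We use the classical isoperimetric inequality $|\partial F|^2\ge A(4\pi-A)$ for a domain $F\subset S^2$ of area $A$. Like Hales, we also use the general existence and regularity theorem for soap bubbles in surfaces.

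**Existence and regularity** ([9, Theorem 2.3 and Corollary 3.3]; for the pressures, [11, Proposition 2.5]; see also [2, §2]). *A least-length partition of $S^2$ with prescribed positive areas exists. Up to null sets, the boundary of any such partition is a finite network $\Gamma$ of curves of constant geodesic curvature, meeting in threes at $120^\circ$. Each edge separates two different regions. There are pressures $P_i$ such that an edge with $R_i$ on its left and $R_j$ on its right has curvature $P_i-P_j$.*

The components of $S^2\setminus\Gamma$ are called *faces*. The next lemma is a well-known sliding argument (compare [11, Lemma 2.11]). We include the proof for completeness.

**Lemma 1.** *In a minimizer with $N\ge4$ regions, $\Gamma$ is connected and two faces share at most one edge.*

*Proof.* It is impossible to deform $\Gamma$, keeping its length and the areas fixed, until two parts of it first touch. The limiting partition would either be shorter, if arcs overlap, or be a minimizer with at least four arcs meeting at a point. If $\Gamma$ were disconnected, rotating one component would give such a deformation. So $\Gamma$ is connected.

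Along a unit-speed edge $x(s)$ of curvature $\kappa$, the vector $J=x\times\dot x+\kappa x$ is constant. (Up to sign, it is the quasi-center of [7].) The edge lies on the circle $J\cdot x=\kappa$ and has direction $J\times x$. For the three edges leaving a vertex, both the tangents and the curvatures sum to zero. Hence their vectors $J$ sum to zero.

Suppose that faces $F,F'$ share two edges $\sigma,\sigma'$, both oriented with $F$ on the left. Draw a Jordan curve through $F$ and $F'$ that crosses each of these edges once and meets $\Gamma$ nowhere else. Say $\sigma$ enters its inside and $\sigma'$ leaves it. Summing over the inside vertices shows that $\sigma$ and $\sigma'$ have the same $J$. They also have the same $\kappa$, so they lie on one oriented circle.

Rotate the inside part of $\Gamma$ about the axis of this circle, lengthening $\sigma$ and shortening $\sigma'$ equally. The total length is unchanged. Faces other than $F,F'$ stay fixed or move rigidly. The moving parts of $\partial F$ and $\partial F'$ are paths with both ends on the circle, so the rotation field has zero flux through them. Thus all areas are unchanged. A first contact occurs at the latest when $\sigma'$ shrinks to a point, which is a contradiction. $\square$

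Since $\Gamma$ is connected and the three faces at each vertex are distinct, every face is a disc bounded by a simple closed curve.

## 3. Reduction to a weight on arcs

Write $|\sigma|$ for the length of an oriented smooth arc $\sigma$ in $S^2$, and $\bar\sigma$ for the reversed arc. Fix $N\ge4$ and put
$$E=3N-6,\qquad \beta=\sqrt{\frac{N-1}{2N-1}}\in\Big(\frac12,\frac1{\sqrt2}\Big).$$

**Proposition 2.** *There are constants $\gamma>1+\beta$ and $\nu\ge0$ with*
$$E(\gamma\ell_N+\nu)=4\pi\sqrt{N-1},\tag{1}$$
*and a real function $w$ on oriented smooth arcs, with the following properties.*

**(a)** *If $\sigma_1,\dots,\sigma_n$ form the positively oriented boundary of a disc of area $A\le4\pi/N$, then $\sum_jw(\sigma_j)\ge\sqrt{N-1}\,A$.*

**(b)** *$w(\sigma)\le|\sigma|$.*

**(c)** *$w(\sigma)+w(\bar\sigma)\le\gamma|\sigma|+\nu$, with equality only if $\sigma$ is a geodesic of length $\ell_N$.*

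We prove this in Sections 4 and 5.

*Proof of the Theorem.* It suffices to consider a minimizer. In each region choose one face of largest area and call it a *main* face. For $j=0,1,2$, let $L_j$ be the total length of the edges that border exactly $j$ main faces.

By Lemma 1, the edges between main faces are dual to the edges of a simple planar graph on $N$ vertices. So there are at most $E$ of them. Sum (a) over the main faces, using (c) on these edges and (b) on the others. This gives
$$\sqrt{N-1}\sum_{F\text{ main}}\operatorname{area}(F)\le\gamma L_2+E\nu+L_1 .$$

Any other face has area $A\le2\pi/N$. By the isoperimetric inequality its perimeter is at least $\sqrt{2N-1}\,A$. Hence
$$\sqrt{N-1}\sum_{F\text{ not main}}\operatorname{area}(F)\le\beta(L_1+2L_0).$$

The areas sum to $4\pi$. Adding the two inequalities and using (1) and $2\beta<1+\beta<\gamma$, we obtain
$$\gamma E\ell_N\le\gamma L_2+(1+\beta)L_1+2\beta L_0\le\gamma L .$$
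This is the required bound.

Suppose equality holds. Then $L_0=L_1=0$, so every face is main and has area $4\pi/N$. By (c), every edge is a geodesic of length $\ell_N$. By Gauss–Bonnet each face has $6-12/N$ sides, so $N\in\{4,6,12\}$. A connected network of geodesics of length $\ell_N$, meeting in threes at $120^\circ$, is determined by any one of its edges. Therefore $\Gamma$ is congruent to the regular network. Conversely, the three regular networks attain the bound. $\square$

## 4. The weight, and proofs of (a) and (b)

Let $S^3\subset\mathbb C^2$ be the unit sphere. Its distance $d$ is given by $\cos d(p,q)=\operatorname{Re}\langle q,p\rangle$, where the Hermitian product is linear in its first argument. The Hopf map $S^3\to S^2$ is
$$(z_1,z_2)\mapsto(2z_1\bar z_2,\ |z_1|^2-|z_2|^2).$$
A path $q(s)$ in $S^3$ is *horizontal* if $\langle\dot q,q\rangle=0$. We recall two classical facts [8, 10].

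- Every arc $\sigma$ in $S^2$ has a horizontal lift, unique up to a constant factor $e^{i\psi}$. The lift has length $|\sigma|/2$. If the lift is a geodesic, then so is $\sigma$.
- If a horizontal lift of the positively oriented boundary of a disc of area $A$ starts at $p$, then it ends at $e^{iA/2}p$.

Explicitly, in polar coordinates $(\rho,\varphi)$ on $S^2$, the lift is $e^{i\psi}(\cos\frac\rho2,\ e^{-i\varphi}\sin\frac\rho2)$ with $d\psi=\frac12(1-\cos\rho)\,d\varphi$. The second fact is then Stokes' theorem.

Put
$$\lambda=1-\frac2N,\qquad \mu=\sqrt{1-\lambda^2}=\frac{2\sqrt{N-1}}N .$$
For $p,q\in S^3$, the function $u\mapsto u-d(p,e^{i\lambda u}q)$ increases at rate at least $1-\lambda$. It therefore has a unique zero $\Phi(p,q)\in[0,\pi]$, which is a Lipschitz function of $(p,q)$. Moreover,
$$\Phi(p,q)\le u\iff d(p,e^{i\lambda u}q)\le u .\tag{2}$$

The function $\Phi$ satisfies the triangle inequality. Indeed, if $u=\Phi(p,q)$ and $v=\Phi(q,q')$, then
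$$d(p,e^{i\lambda(u+v)}q')\le d(p,e^{i\lambda u}q)+d(q,e^{i\lambda v}q')=u+v,$$
so $\Phi(p,q')\le u+v$ by (2).

**Definition.** If a horizontal lift of $\sigma$ runs from $p$ to $q$, set
$$w(\sigma)=2\mu\,\Phi(p,q).$$
This does not depend on the choice of lift.

*Proof of (a).* Lift the whole boundary to a horizontal path from $p$ to $e^{iA/2}p$. The number $u=NA/4$ satisfies $\lambda u+A/2=u\le\pi$, so $\Phi(p,e^{iA/2}p)=u$. By the triangle inequality, $\sum_jw(\sigma_j)\ge2\mu u=\sqrt{N-1}\,A$. $\square$

*Proof of (b).* Let $q(s)$, $0\le s\le l=|\sigma|/2$, be a unit-speed horizontal lift. The path $e^{i\lambda s/\mu}q(s)$ has speed $\sqrt{1+\lambda^2/\mu^2}=1/\mu$, and hence length $l/\mu$. By (2), $\Phi(q(0),q(l))\le l/\mu$. $\square$

## 5. Proof of (c)

We bound the rate at which the round trip $\Phi(p,q)+\Phi(q,p)$ can grow as $q$ moves horizontally.

### Step 1. Auxiliary functions and the constant $\gamma$

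For $0<t<t_*:=\pi/(1+\lambda)$ we have $\lambda t<\pi/2$. On this interval define
$$C=\frac{\cos t}{\cos\lambda t},\qquad S=\frac{\sin t}{\sin\lambda t},\qquad T=\tan\lambda t,\qquad D=S-\lambda C,\qquad k=\frac{\lambda S-C}{D}.$$
Since
$$S\pm C=\frac{\sin((1\pm\lambda)t)}{\sin\lambda t\,\cos\lambda t}>0,$$
we have $D>0$. With $\operatorname{sinc}x=(\sin x)/x$, we also get
$$r:=\frac{1-k}{1+k}=\frac{\operatorname{sinc}((1+\lambda)t)}{\operatorname{sinc}((1-\lambda)t)} .$$
The logarithmic derivative of $r$ is negative, because $x\cot x$ decreases on $(0,\pi)$. So $r$ decreases from $1$ to $0$, and $k$ increases from $0$ to $1$. Consequently
$$G:=\sqrt{1-k^2}\,\cos\lambda t$$
is strictly decreasing. Directly from the definitions,
$$C'=-DT,\qquad S'=-\frac{kD}{T},\qquad D^2(1-k^2)=\mu^2(S^2-C^2),\tag{3}$$
$$1-C^2=(S^2-C^2)\sin^2\lambda t=T^2(S^2-1).\tag{4}$$
It follows that
$$(\arccos C)'=\frac{DT}{\sqrt{1-C^2}}=\frac\mu G .\tag{5}$$

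Let $t_0=\pi/(6\lambda)<t_*$, so that $C(t_0)=\cos(\ell_N/2)$. Define
$$\gamma=2G(t_0)=\sqrt{3\,(1-k(t_0)^2)},\qquad \nu=4\mu t_0-\gamma\ell_N .$$
Then (1) holds. We check that $\gamma>1+\beta$.

For $N\ge6$ we have $(1+\lambda)t_0\le5\pi/12$, so $r(t_0)\ge\operatorname{sinc}(5\pi/12)>0.96/1.31>5/7$. Hence $k(t_0)<1/6$, and
$$\gamma^2>\tfrac{35}{12}>\tfrac32+\sqrt2>(1+\beta)^2 .$$

For $N=5$ the same conclusion follows from $r(t_0)=1/(8\sin\frac\pi{18})>9/(4\pi)>5/7$. For $N=4$ we have $k(t_0)=1/5$, so $\gamma>5/3>1+\sqrt{3/7}$.

In particular, $G(t_0)>1/\sqrt2$. Put $\widehat G=\max(G,1/\sqrt2)$, extended continuously to $[0,t_*]$.

### Step 2. A differential inequality

Let $q(s)$, $0\le s\le l=|\sigma|/2$, be a unit-speed horizontal lift of $\sigma$, and let $p=q(0)$. Define Lipschitz functions $t(s)\ge0$ and $\delta(s)\in[-\pi/2,\pi/2]$ by
$$\Phi(p,q(s))=t+\delta,\qquad \Phi(q(s),p)=t-\delta .$$
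Then $t(0)=0$ and $w(\sigma)+w(\bar\sigma)=4\mu\,t(l)$. We claim that
$$\mu\,|\dot t|\le\widehat G(t)\quad\text{for almost every }s.\tag{6}$$

The three points $p$ and $e^{i\lambda(\delta\pm t)}q$ have mutual distances $t+\delta$, $t-\delta$ and $\min(2\lambda t,\,2\pi-2\lambda t)$. A spherical triangle has perimeter at most $2\pi$, so $t\le t_*$. Where $t$ takes one of the extreme values $0$ and $t_*$, we have $\dot t=0$ almost everywhere. We may therefore assume $0<t<t_*$, and evaluate the functions of Step 1 at $t(s)$.

Put $\zeta=\langle q,p\rangle$. The definition of $\Phi$ gives
$$\cos(\delta\pm t)=\operatorname{Re}\big(e^{i\lambda(\delta\pm t)}\zeta\big).$$
Adding and subtracting these two equations, we find
$$\zeta=e^{-i\lambda\delta}\,(C\cos\delta+iS\sin\delta).\tag{7}$$

Since $q,\dot q$ form a unitary basis of $\mathbb C^2$, we have $|\zeta|^2+|\dot\zeta|^2=1$. By (4) and (7), this gives
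$$|\dot\zeta|^2=(1-C^2)(\cos^2\delta-T^{-2}\sin^2\delta).$$
Hence $\cos\delta\ne0$, the number $y=(\tan\delta)/T$ lies in $[-1,1]$, and
$$|\dot\zeta|^2=(1-C^2)(1-y^2)\cos^2\delta .\tag{8}$$

Differentiate (7) using (3):
$$e^{i\lambda\delta}\dot\zeta=D\cos\delta\,\Big[-(T+iky)\,\dot t+i(1-ikTy)\,\dot\delta\Big].$$
Multiply by $1+ikTy$ and take real parts. This eliminates $\dot\delta$ and yields
$$DT\cos\delta\,(1-k^2y^2)\,|\dot t|\le|\dot\zeta|\sqrt{1+k^2T^2y^2}.$$
By (5) and (8), it follows that
$$\mu^2\dot t^2\le G^2\,\frac{(1-y^2)(1+k^2T^2y^2)}{(1-k^2y^2)^2}=\theta G^2+\theta(1-\theta)k^2,
\qquad \theta:=\frac{1-y^2}{1-k^2y^2}\in[0,1].$$
The equality uses $G^2(1+T^2)=1-k^2$ and $1-\theta=(1-k^2)y^2/(1-k^2y^2)$. Finally, $k^2\le1-G^2$ and $1\le2\widehat G^2$, so
$$\mu^2\dot t^2\le\theta^2G^2+\theta(1-\theta)\le\big(1-(1-\theta)^2\big)\,\widehat G^2 .$$
This proves (6). It also shows that equality in (6) requires $\theta=1$, that is, $\delta=0$.

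### Step 3. Integration

For $0\le x\le t_*$, let
$$H(x)=\int_0^x\frac{\mu}{\widehat G}.$$
Since $\widehat G$ is nonincreasing, $H$ is convex. Up to a point beyond $t_0$ we have $\widehat G=G$. On that range $H$ is strictly convex and, by (5), equals $\arccos C$. Thus $H(t_0)=\ell_N/2$ and $H'(t_0)=2\mu/\gamma$.

By (6), $\frac{d}{ds}H(t(s))\le1$ almost everywhere. Integrating, and then using the tangent line to $H$ at $t_0$, we get
$$\frac{|\sigma|}2\ \ge\ H(t(l))\ \ge\ \frac{\ell_N}2+\frac{2\mu}\gamma\,\big(t(l)-t_0\big).\tag{9}$$
Multiplying by $2\gamma$ and rearranging gives
$$w(\sigma)+w(\bar\sigma)=4\mu\,t(l)\le\gamma|\sigma|+\nu .$$
Since $w\ge0$, letting $|\sigma|\to0$ shows that $\nu\ge0$.

Suppose equality holds throughout (9). Strict convexity gives $t(l)=t_0$, so $|\sigma|=\ell_N$. Also $\mu\dot t=\widehat G(t)$ almost everywhere. Hence $\delta=0$ almost everywhere, and $\delta(l)=0$ by continuity. Now (7) gives $\zeta(l)=C(t_0)=\cos l$, that is, $d(p,q(l))=l$. The lift is therefore a geodesic, and so is $\sigma$.

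This proves (c), and completes the proofs of Proposition 2 and the Theorem. $\blacksquare$
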